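\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Cee{\mathbb{C}}
\def\scrO{\mathcal{O}}
\def\hX{\widehat{X}}
\def\tC{\widetilde{C}}
\def\tO{\widetilde{\mathcal{O}}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\Vol{\operatorname{Vol}}
\def\Car{\operatorname{Car}}

\title{The volume and the geometric genus of an isolated hypersurface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the volume of an isolated hypersurface singularity of dimension $n\ge 2$ is at most $(n+1)!$ times its geometric genus, and that this constant is optimal. For surfaces this is a theorem of Enokizono. The same bound holds for the multiplicity of the adjoint ideal, and so gives a bound for every plurigenus. The proof is by reduction to positive characteristic, and rests on a new inequality for ideals on complete intersection curves. The method also bounds the volume by a Du Bois invariant, and adds an optimal correction term, involving the first normal Hilbert coefficient, to Lech's inequality.
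\end{abstract}
\maketitle

\section{Introduction}\label{section1}

The failure of canonical and pluricanonical forms to extend over a resolution is a basic measure of the complexity of a singular point. For canonical forms, it is recorded by the geometric genus, an invariant of Hodge theoretic nature. For pluricanonical forms, it is recorded by the plurigenera, whose growth was studied by Kn\"oller \cite{Knoller}, Ishii \cite{Ishii} and Wahl \cite{Wahl}. Their work led to the \textsl{volume} of an isolated singularity, as developed by Boucksom--de Fernex--Favre \cite{BdFF} and Fulger \cite{Fulger}. The geometric genus does not control the plurigenera in general: for the cone over an elliptic normal curve of degree $d$, it is $1$, while the second plurigenus is $d+1$. Our goal is to determine the sharp relation between these invariants for hypersurface singularities of every dimension.

We first recall the definitions.

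\begin{definition}\label{def1}
Let $(X,x)$ be an isolated Gorenstein singularity over $\Cee$ of dimension $n\ge 2$, and let $\pi\colon \hX\to X$ be a log resolution with reduced exceptional divisor $E$. For $m\ge 1$, the \textsl{plurigenera} and the \textsl{log plurigenera} are
$$\gamma_m=\dim \big(\omega_X^{\otimes m}/\pi_*\scrO_{\hX}(mK_{\hX})\big),\qquad 
\lambda_m=\dim \big(\omega_X^{\otimes m}/\pi_*\scrO_{\hX}(mK_{\hX}+mE)\big).$$
The \textsl{geometric genus} is $p_g=\gamma_1=\dim R^{n-1}\pi_*\scrO_{\hX}$. We set
$$\Vol(X)=\limsup_{m\to\infty}\frac{n!\,\lambda_m}{m^n},\qquad \Vol_\gamma(X)=\limsup_{m\to\infty}\frac{n!\,\gamma_m}{m^n}.$$
The \textsl{adjoint ideal} $\fa\subseteq\scrO_X$ is defined by $\pi_*\omega_{\hX}=\fa\cdot\omega_X$. Its colength is $p_g$. We denote its Hilbert--Samuel multiplicity by $e(\fa)$, with $e(\fa)=0$ if $\fa=\scrO_X$.
\end{definition}

Here $\Vol(X)$ is the volume of \cite{BdFF} and \cite{Fulger}. If $n=2$, then $\Vol_\gamma(X)=-K^2$, where $K$ is the canonical cycle of the minimal resolution. In his work on Durfee's conjecture, Enokizono \cite{Eno1}, \cite{Eno2} proved an inequality which, by Laufer's formula \cite{Laufer}, gives the following:

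\begin{theorem}\label{thmEno}
If $X\subseteq\Cee^3$ is an isolated surface singularity, then $-K^2\le 6p_g$. \qed
\end{theorem}

This is a local counterpart of the inequality $K^2\ge 6\chi$ for minimal surfaces of general type whose Albanese map is birational onto its image, conjectured by Reid and recently proved by Du--Ling \cite{DL}. The arguments of \cite{Eno1}, \cite{Eno2} and \cite{DL} are particular to surfaces. In dimension $n\ge3$, Lech's inequality \cite{Lech} gives $\Vol_\gamma(X)\le n!\operatorname{mult}_x(X)\,p_g$, with a coefficient which is unbounded. To our knowledge, the sharp analogue of Theorem~\ref{thmEno} has remained open in every dimension $n\geq 3$. We establish it here:

\begin{theorem}\label{main}
Let $X$ be an isolated hypersurface singularity of dimension $n\ge 2$. Then
$$\Vol(X)\le \Vol_\gamma(X)\le e(\fa)\le (n+1)!\,p_g.$$
Moreover, for every $m\ge 1$,
$$\gamma_m\le (n+1)\,m(m+1)\cdots(m+n-1)\,p_g.$$
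For every $n$, the constant $(n+1)!$ is optimal, even as a bound for $\Vol(X)/p_g$.
\end{theorem}

\begin{remark}
(i) Durfee's inequality $(n+1)!\,p_g\le\mu$, where $\mu$ is the Milnor number, estimates $p_g$ from the other side with the same constant. For $n\ge 3$, it follows from a recent theorem of Liu--Yau--Zhang \cite[Theorem 1]{LYZ}, who also describe an earlier approach of Du. We do not use it.

\smallskip\noindent
(ii) For an isolated complete intersection singularity of codimension $r$, we prove that $r\,e(\fa)\le (n+r)!\,p_g$ (Theorem~\ref{mainlci}). We do not determine the optimal constant when $r\ge 2$.
\end{remark}

Let $s_0$ be the number of spectral numbers of the hypersurface $X$ in the open interval $(0,1)$. Then $s_0\le p_g$, and $s_0$ is equal to the Du Bois invariant $\dim R^{n-1}\pi_*\scrO_{\hX}(-E)$, which vanishes exactly when $X$ is Du Bois \cite{Steenbrink}. A normal Gorenstein Du Bois singularity is log canonical \cite{Kovacs}, and so has volume zero. The next result is a quantitative form of this implication.

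\begin{theorem}\label{mainDB}
If $X$ is an isolated hypersurface singularity of dimension $n\ge 2$, then
$$\Vol(X)\le (n+2)\,n!\,s_0.$$
\end{theorem}

The best constant in Theorem~\ref{mainDB} is at least $(n+1)!$, so ours is within a factor $(n+2)/(n+1)$ of it. We deduce the theorem from a statement about arbitrary ideals. Let $R$ be the local ring of $\Cee^N$ at the origin, $N\ge 2$, and let $I\subseteq R$ be $\fm$-primary. Lech's inequality says that $N!\,\ell(R/I)\ge e(I)$. The \textsl{first normal Hilbert coefficient} $\bar e_1(I)$ is defined by
$$\ell\big(R/\overline{I^m}\big)=e(I)\binom{m+N-1}{N}-\bar e_1(I)\binom{m+N-2}{N-1}+O(m^{N-2}).$$

\begin{theorem}\label{mainLech}
In the above notation, $\kappa(I)=(N-1)e(I)-2\bar e_1(I)$ is positive, and
$$N!\,\ell(R/I)\ge e(I)+\kappa(I).$$
For every $N$, the coefficient $1$ of $\kappa(I)$ is optimal.
\end{theorem}

The case $N=2$ is a classical consequence of the Hoskin--Deligne formula. For a different refinement of Lech's inequality, in terms of mixed multiplicities with the maximal ideal, see \cite{HSV}.

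All three theorems are consequences of the following inequality for curves.

\begin{theorem}\label{maincurve}
Let $k$ be an algebraically closed field, and let $C\subseteq\mathbb{A}^N_k$, $N\ge 2$, be the germ at $0$ of a reduced complete intersection curve, with delta invariant $\delta$. For every ideal $I\subseteq\scrO_C$ of finite colength,
$$N!\,\ell(\scrO_C/I)\ge N\,e(I)-2\delta.$$
\end{theorem}

To prove it, we reduce modulo $p$ and filter a Frobenius power of $I$ by monomials in the equations of $C$. The graded pieces are ideals of $\scrO_C$. Multiplying suitable elements and applying the Cartier operator gives a lower bound for the sum of the multiplicities of $N$ of these ideals, and we then average over a simplex of exponents.

Several ingredients come from elsewhere. Frobenius powers give a well known proof of Lech's inequality (cf.\ \cite{WY}). The product of the $(q-1)$st powers of the equations plays the same role as in Fedder's criterion \cite{Fedder}. The Cartier operator is also used in \cite{LYZ}, to bound $p_g$ from above. Our averaging step is in the spirit of the theory of subadditive functions of Gomory--Johnson \cite{GJ}.

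\medskip

The paper is organized as follows. Section~\ref{section2} contains standard facts about curves and the Cartier operator, and computes the delta invariant of the curve cut out by general elements of an ideal. Theorem~\ref{maincurve} is proved in Section~\ref{section3}. In Section~\ref{section4}, we deduce the inequalities of Theorems~\ref{main}, \ref{mainDB} and \ref{mainLech}. The examples of Section~\ref{section5} establish the assertions of optimality.

\subsection*{Notations and Conventions}
We write $\ell$ for length and $\fm$ for the maximal ideal of a local ring. An isolated complete intersection singularity is finitely determined, so we take it to be defined by polynomials and choose an affine representative which is smooth away from $x$. Log resolutions are projective, and are isomorphisms away from the given point. In characteristic $p$, the letter $q$ denotes a power of $p$, and $J^{[q]}$ is the ideal generated by the $q$th powers of the elements of $J$.

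\section{Preliminary results}\label{section2}

\subsection{Complete intersection curves}\label{sscurves}
Let $k$ be algebraically closed, let $R$ be the local ring of $\mathbb{A}^N_k$ at $0$, with coordinates $x_1,\dots,x_N$, and let
$$\scrO_C=R/(y_1,\dots,y_{N-1})$$
be reduced of dimension one. Let $\tO$ be its normalization, so that $\delta=\ell(\tO/\scrO_C)$. Denote by $v_1,\dots,v_b$ the valuations at the closed points of the normalization. We use the same notation for the orders of differential forms. If $\fb\subseteq\scrO_C$ has finite colength, then
$$e(\fb)=\ell(\tO/\fb\tO)=\sum_{i=1}^b v_i(\fb).$$
Since $\delta+\ell(\scrO_C/\fb)=\ell(\tO/\fb)\ge\ell(\tO/\fb\tO)$, we have
\begin{equation}\label{eqlength}
\ell(\scrO_C/\fb)\ge e(\fb)-\delta.
\end{equation}

Put $dx=dx_1\wedge\dots\wedge dx_N$ and $Y=y_1\cdots y_{N-1}$. The Poincar\'e residue $\eta$ of $dx/Y$ is a rational $1$-form on $C$ which generates $\omega_C$. The following is the usual description of the conductor of a Gorenstein curve (cf.\ \cite[Chapter IV, \S11]{Serre}):

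\begin{lemma}\label{conductor}
Let $c_i=-v_i(\eta)$. Then the conductor of $\scrO_C$ is $\{h\in\tO : v_i(h)\ge c_i \text{ for all } i\}$, and $\sum_i c_i=2\delta$. In particular, every integer $\ge c_i$ is of the form $v_i(h)$ with $h\in\scrO_C$. \qed
\end{lemma}

\subsection{The Cartier operator}
Suppose that $k$ has characteristic $p$, and fix $q=p^s$. On a smooth variety over $k$, let $\Car$ be the $s$th iterate of the Cartier operator on forms of top degree \cite[\S1.3]{BK}. It is independent of coordinates, and in \'etale coordinates $z_1,\dots,z_m$ it is given by
$$\Car\Big(\sum_{0\le\beta_j\le q-1}h_\beta^q\,z^\beta\,dz\Big)=h_{(q-1,\dots,q-1)}\,dz.$$
Define $\Phi\colon R\to R$ by $\Car(h\,dx)=\Phi(h)\,dx$. Then $\Phi$ is additive and $\Phi(g^qh)=g\,\Phi(h)$. Hence $\Phi(J^{[q]})\subseteq J$ for every ideal $J$ of $R$. A bar will denote restriction to $C$.

\begin{lemma}\label{cartier}
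In the above notation:
\begin{enumerate}
\item[\rm(i)] For all $a\in R$, we have $\overline{\Phi(aY^{q-1})}\,\eta=\Car(\bar a\eta)$.
\item[\rm(ii)] If a $1$-form on a smooth curve has order exactly $q(l+1)-1$ at a point, then its image under $\Car$ has order exactly $l$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It is enough to check this near a general point of each component of $C$. There $C$ is smooth, and we can choose $t$ so that $y_1,\dots,y_{N-1},t$ are \'etale coordinates. Write $dx=u\,dy_1\wedge\dots\wedge dy_{N-1}\wedge dt$, so that $\eta=\bar u\,dt$, and expand
$$au=\sum_{\beta,j}h_{\beta,j}^q\,y^\beta t^j,$$
with all exponents between $0$ and $q-1$. After multiplication by $Y^{q-1}$, a term with $\beta\ne0$ is divisible by some $y_i^q$, so its image under $\Car$ vanishes on $C$. The terms with $\beta=0$ then give
$$\Phi(aY^{q-1})\,u\equiv h_{0,q-1}\pmod{(y_1,\dots,y_{N-1})}.$$
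On the other hand, $\bar a\bar u=\sum_j\bar h_{0,j}^{\,q}\,t^j$, and thus $\Car(\bar a\eta)=\bar h_{0,q-1}\,dt$.

\smallskip\noindent
(ii) This follows from the formula $\Car\big(\sum_j a_jt^j\,dt\big)=\sum_l a_{q(l+1)-1}^{1/q}\,t^l\,dt$, where $t$ is a local parameter and $a_j\in k$.
\end{proof}

\subsection{Curves cut out by general elements}\label{ssgeneral}
We return to $k=\Cee$. Let $(X,x)\subseteq(\Cee^N,0)$ be an isolated complete intersection singularity of dimension $n\ge2$; the case $X=\Cee^N$ is allowed. Let $I\subseteq\scrO_{X,x}$ be $\fm$-primary. Choose a log resolution $\pi\colon\hX\to X$ of $X$ and $I$, with exceptional divisor $E=\sum_iE_i$, and write $I\scrO_{\hX}=\scrO_{\hX}(-F)$. Let $K=K_{\hX/X}$ be the divisor of the pullback of a generator of $\omega_X$. Both $F$ and $K$ are supported on $E$.

For a divisor $D=\sum_id_iE_i$, the intersection number
$$D\cdot(-F)^{n-1}=\sum_id_i\,(-F|_{E_i})^{n-1}$$
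is defined. It is nonnegative if $D$ is effective, because $\scrO_{\hX}(-F)$ is globally generated. By \cite[\S1.6.B]{Laz}, $e(I)=F\cdot(-F)^{n-1}$.

\begin{lemma}\label{general}
Let $g_1,\dots,g_{n-1}$ be general linear combinations of a set of generators of $I$, and let $C\subseteq X$ be the germ which they define. Then $C$ is a reduced complete intersection curve in $\Cee^N$, and
$$\ell(\scrO_C/I\scrO_C)=\ell(\scrO_X/I),\qquad e(I\scrO_C)=e(I),\qquad 2\delta(C)=(n-1)e(I)-K\cdot(-F)^{n-1}.$$
\end{lemma}

\begin{proof}
Write $\operatorname{div}(\pi^*g_j)=F+H_j$. The $H_j$ are general members of a base point free linear system. By Bertini's theorem, $E+\sum_jH_j$ has simple normal crossings. Thus $\tC=H_1\cap\dots\cap H_{n-1}$ is a smooth curve which meets $E$ in finitely many points, and $\pi$ identifies $\tC-E$ with $C-\{x\}$. It follows that $C$ is a complete intersection curve, smooth away from $x$ and therefore reduced, and that $\tC$ is its normalization.

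The first equality holds because $g_j\in I$. For the second, we have $e(I\scrO_C)=\deg (F|_{\tC})=F\cdot(-F)^{n-1}$. Finally, let $\omega$ be the generator of $\omega_X$ given by the Poincar\'e residue. The form $\pi^*\big(\omega/(g_1\cdots g_{n-1})\big)$ has divisor $K-(n-1)F-\sum_jH_j$. Its iterated residue along $\tC$ is $\pm\eta$, so that
$$\operatorname{div}(\eta)=\big(K-(n-1)F\big)|_{\tC}.$$
By Lemma~\ref{conductor}, this divisor has degree $-2\delta(C)$, which gives the third equality.
\end{proof}

\section{An inequality for complete intersection curves}\label{section3}

In this section, we prove Theorem~\ref{maincurve}. We keep the notation of \S\ref{sscurves}, and assume for now that $k$ has characteristic $p$.

\subsection{A filtration of the Frobenius power}
Let $J\subseteq R$ be the preimage of $I$. Since $R$ is free of rank $q^N$ over its subring of $q$th powers,
$$\ell(R/J^{[q]})=q^N\ell(R/J)=q^N\ell(\scrO_C/I).$$
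Put $B=R/(y_1^q,\dots,y_{N-1}^q)$. As $y_i\in J$ for all $i$, we have $R/J^{[q]}=B/J^{[q]}B$.

Order $\mathbb{N}^{N-1}$ lexicographically, and let $Q=\{0,\dots,q-1\}^{N-1}$. The largest element of $Q$ is $\tau=(q-1,\dots,q-1)$. For $\alpha\in Q$, let $B^{\ge\alpha}$ and $B^{>\alpha}$ be the ideals of $B$ generated by the monomials $y^\beta$ with $\beta\ge\alpha$ and with $\beta>\alpha$ respectively. A monomial whose exponent is not in $Q$ is zero in $B$. Hence these ideals form a finite filtration of $B$, with $B^{>\tau}=0$.

Since the $y_i$ form a regular sequence, $B$ is flat over $k[y_1,\dots,y_{N-1}]/(y_1^q,\dots,y_{N-1}^q)$. The corresponding filtration of the latter ring has quotients of length one. Therefore multiplication by $y^\alpha$ induces an isomorphism
$$\scrO_C\xrightarrow{\ \cong\ }B^{\ge\alpha}/B^{>\alpha}.$$

\begin{definition}
For $\alpha\in Q$, let $\fb_\alpha\subseteq\scrO_C$ be the ideal which corresponds under this isomorphism to the image of $J^{[q]}B\cap B^{\ge\alpha}$. Explicitly, for $a\in R$,
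$$\bar a\in\fb_\alpha\iff ay^\alpha\in J^{[q]}B+B^{>\alpha}.$$
\end{definition}

The induced filtration of $B/J^{[q]}B$ has quotients $\scrO_C/\fb_\alpha$. Thus every $\fb_\alpha$ has finite colength, and
\begin{equation}\label{eqsum}
q^N\ell(\scrO_C/I)=\sum_{\alpha\in Q}\ell(\scrO_C/\fb_\alpha).
\end{equation}
The main step is the following estimate.

\begin{proposition}\label{key}
Suppose that $\alpha^1,\dots,\alpha^m\in Q$ satisfy $\alpha^1+\dots+\alpha^m=\tau$. Then
$$\sum_{j=1}^m e(\fb_{\alpha^j})\ge q\,\big(m\,e(I)-2\delta\big).$$
\end{proposition}

\begin{proof}
Fix $i$ with $1\le i\le b$. For each $j$, choose $a_j\in R$ such that $\bar a_j\in\fb_{\alpha^j}$ and $v_i(\bar a_j)=v_i(\fb_{\alpha^j})$. There exist $w_j\in B^{>\alpha^j}$ such that
$$u_j=a_jy^{\alpha^j}+w_j\in J^{[q]}B.$$
The lexicographic order is compatible with addition, so every term of the product $u_1\cdots u_m$ which involves some $w_j$ lies in $B^{>\tau}=0$. Setting $a=a_1\cdots a_m$, we find that $u_1\cdots u_m=aY^{q-1}$ in $B$. Hence, in $R$,
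$$aY^{q-1}\in\big(J^m+(y_1,\dots,y_{N-1})\big)^{[q]}.$$
Multiply by an arbitrary $h\in R$ and apply $\Phi$. By Lemma~\ref{cartier}(i),
\begin{equation}\label{eqcar}
\Car(\bar h\bar a\eta)\in I^m\eta\qquad\text{for all }\bar h\in\scrO_C.
\end{equation}

Let $l=\lfloor v_i(\bar a)/q\rfloor$, so that $v_i(\bar a)\le q(l+1)-1$. By Lemma~\ref{conductor}, there is an $\bar h\in\scrO_C$ with
$$v_i(\bar h)=c_i+q(l+1)-1-v_i(\bar a).$$
Then $v_i(\bar h\bar a\eta)=q(l+1)-1$, and $v_i(\Car(\bar h\bar a\eta))=l$ by Lemma~\ref{cartier}(ii). Comparing with (\ref{eqcar}) gives $l\ge m\,v_i(I)-c_i$. Thus
$$\sum_{j=1}^m v_i(\fb_{\alpha^j})=v_i(\bar a)\ge ql\ge q\,\big(m\,v_i(I)-c_i\big).$$
Now sum over $i$ and use $\sum_ic_i=2\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{maincurve} in positive characteristic}
Consider the simplex
$$S=\{\sigma=(\sigma_1,\dots,\sigma_N)\in\mathbb{N}^N:\sigma_1+\dots+\sigma_N=q-1\},\qquad \#S=\binom{q+N-2}{N-1}.$$
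The map $\sigma\mapsto\alpha(\sigma)=(\sigma_1,\dots,\sigma_{N-1})$ embeds $S$ in $Q$. Let $T\colon S\to S$ be the cyclic permutation of the $N$ coordinates. For every $\sigma\in S$,
$$\alpha(\sigma)+\alpha(T\sigma)+\dots+\alpha(T^{N-1}\sigma)=\tau,$$
because each coordinate of the left hand side equals $\sigma_1+\dots+\sigma_N$. Apply Proposition~\ref{key} to these $N$ exponents and sum over $\sigma$. Since $T$ is a bijection, we obtain
$$N\sum_{\sigma\in S}e(\fb_{\alpha(\sigma)})\ge \#S\cdot q\,\big(N\,e(I)-2\delta\big).$$
Discard the terms of (\ref{eqsum}) with $\alpha\notin\alpha(S)$, and apply (\ref{eqlength}) to the others. This gives
$$q^N\ell(\scrO_C/I)\ge\binom{q+N-2}{N-1}\left(\frac{q}{N}\big(N\,e(I)-2\delta\big)-\delta\right).$$
Dividing by $q^N$ and letting $q\to\infty$, we conclude that $N!\,\ell(\scrO_C/I)\ge N\,e(I)-2\delta$. \qed

\subsection{Proof of Theorem~\ref{maincurve} in characteristic zero}
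Represent $C$ by a complete intersection in an affine neighborhood of $0$, smooth away from $0$, and let $\nu\colon\tC\to C$ be its normalization. We may assume that $\scrO_C/I$ is supported at $0$. These data are defined over a finitely generated subring $A$ of $k$. After inverting a nonzero element of $A$, we can arrange the following:
\begin{enumerate}
\item $\tC_A$ is smooth of relative dimension one over $A$, and $\nu_A$ is finite, surjective, and an isomorphism away from the zero section.
\item The $A$-modules $\scrO_{C_A}/I_A$, $\scrO_{\tC_A}/I_A\scrO_{\tC_A}$ and $\operatorname{coker}(\scrO_{C_A}\to\nu_{A*}\scrO_{\tC_A})$ are finite and free.
\end{enumerate}
The ranks in (2) are $\ell(\scrO_C/I)$, $e(I)$ and $\delta$. Let $C_0$ be the geometric fiber over a closed point of $\operatorname{Spec}A$. By (1), it is a complete intersection curve in positive characteristic which is smooth away from $0$, hence reduced, and $\tC_0$ is its normalization. Cokernels commute with base change, so by (2) the three invariants are the same for $(C_0,I_0)$ as for $(C,I)$. The inequality for $C_0$ therefore gives the inequality for $C$. \qed

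\section{Proofs of the main theorems}\label{section4}

Substituting the formulas of Lemma~\ref{general} in Theorem~\ref{maincurve}, we obtain:

\begin{proposition}\label{master}
In the notation of \S\ref{ssgeneral}, let $r=N-n\ge0$ be the codimension of $X$. Then
$$N!\,\ell(\scrO_X/I)\ge r\,e(I)+(F+K)\cdot(-F)^{n-1}.$$
\end{proposition}

\begin{proof}
The right hand side is equal to $Ne(I)-\big((n-1)e(I)-K\cdot(-F)^{n-1}\big)=Ne(I\scrO_C)-2\delta(C)$.
\end{proof}

\subsection{The adjoint ideal and the plurigenera}
The case $r=1$ of the next result gives the inequalities of Theorem~\ref{main}.

\begin{theorem}\label{mainlci}
Let $X\subseteq\Cee^{n+r}$ be an isolated complete intersection singularity of dimension $n\ge2$, with $r\ge1$. Then, for all $m\ge1$,
$$\Vol(X)\le\Vol_\gamma(X)\le e(\fa)\le\frac{(n+r)!}{r}\,p_g\qquad\text{and}\qquad\gamma_m\le e(\fa)\binom{m+n-1}{n}.$$
\end{theorem}

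\begin{proof}
A product of $m$ regular $n$-forms on $\hX$ is a section of $\scrO_{\hX}(mK_{\hX})$. Hence
$$\lambda_m\le\gamma_m\le\ell(\scrO_X/\fa^m).$$
If $p_g=0$, then all of the invariants vanish. Otherwise $\fa$ is $\fm$-primary. Let $\mathfrak{q}\subseteq\fa$ be a minimal reduction. Since $X$ is Cohen--Macaulay, $\mathfrak{q}$ is generated by a regular sequence and has colength $e(\fa)$. Thus
$$\ell(\scrO_X/\fa^m)\le\ell(\scrO_X/\mathfrak{q}^m)=e(\fa)\binom{m+n-1}{n}.$$
This proves the bound for $\gamma_m$, and shows that $\Vol(X)\le\Vol_\gamma(X)\le e(\fa)$.

For the remaining inequality, apply Proposition~\ref{master} to $I=\fa$. If $\omega$ generates $\omega_X$, then $\pi^*(g\omega)$ is regular for every $g\in\fa$. As these $g$ generate $\scrO_{\hX}(-F)$, the divisor $F+K$ is effective. Therefore $(F+K)\cdot(-F)^{n-1}\ge0$, and $(n+r)!\,p_g\ge r\,e(\fa)$.
\end{proof}

\subsection{Lech's inequality}
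We now take $X=\Cee^N$ in \S\ref{ssgeneral}, so that $n=N$ and $r=0$.

\begin{lemma}\label{kappa}
For an $\fm$-primary ideal $I\subseteq R$, we have $\kappa(I)=K\cdot(-F)^{N-1}>0$. Equivalently, $\bar e_1(I)=\delta(C)<(N-1)e(I)/2$, where $C$ is the curve of Lemma~\ref{general}.
\end{lemma}

\begin{proof}
The morphism $\pi$ factors through a birational morphism $\psi$ from $\hX$ to the normalized blowup of $I$. For $i>0$, the sheaf $R^i\psi_*\scrO_{\hX}$ is supported over the origin, in dimension at most $N-2$. By Serre vanishing and the Leray spectral sequence, $R^i\pi_*\scrO_{\hX}(-mF)$ then has length $O(m^{N-2})$. Moreover, $\pi_*\scrO_{\hX}(-mF)=\overline{I^m}$ and $R^i\pi_*\scrO_{\hX}=0$ for $i>0$. Hence, by Riemann--Roch,
\begin{align*}
\ell\big(R/\overline{I^m}\big)&=\chi(\scrO_{mF})+O(m^{N-2})\\
&=\frac{e(I)}{N!}\,m^N+\frac{K\cdot(-F)^{N-1}}{2\,(N-1)!}\,m^{N-1}+O(m^{N-2}).
\end{align*}
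Comparing with the definition of $\bar e_1(I)$ gives $\kappa(I)=K\cdot(-F)^{N-1}$. This number is positive, because every $E_i$ occurs in $K$ with a positive coefficient and $F\cdot(-F)^{N-1}>0$. The second formulation follows from Lemma~\ref{general}.
\end{proof}

Proposition~\ref{master} now reads
\begin{equation}\label{eqLech}
N!\,\ell(R/I)\ge(F+K)\cdot(-F)^{N-1}=e(I)+\kappa(I),
\end{equation}
which is the inequality of Theorem~\ref{mainLech}.

\subsection{The Du Bois invariant}

\begin{proof}[Proof of Theorem~\ref{mainDB}]
Let $N=n+1$, let $f\in R$ define $X$, and let $I=\mathcal{J}(f^{1-\varepsilon})\subseteq R$ be the multiplier ideal, for $0<\varepsilon\ll1$. By \cite{Budur}, for $\alpha\in(0,1)$ the multiplicity of $\alpha$ in the spectrum is the length of $\mathcal{J}(f^{\alpha-\varepsilon})/\mathcal{J}(f^{\alpha})$. Summing over $\alpha$ gives $\ell(R/I)=s_0$.

Choose an embedded log resolution $\rho\colon Z\to\Cee^N$ of $X$ which also principalizes $I$, and write
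$$\rho^*X=\hX+\sum_im_iG_i,\qquad K_{Z/\Cee^N}=\sum_ik_iG_i,\qquad I\scrO_Z=\scrO_Z(-F),\quad F=\sum_ia_iG_i,$$
where the $G_i$ are the exceptional divisors. Then $I=\rho_*\scrO_Z\big(\sum_i(k_i+1-m_i)G_i\big)$, so that
\begin{equation}\label{eqcoef}
m_i\le a_i+k_i+1\qquad\text{for all }i.
\end{equation}
By adjunction, $K_{\hX/X}=\sum_i(k_i-m_i)G_i|_{\hX}$, and $E=\sum_iG_i|_{\hX}$. Thus (\ref{eqcoef}) shows that $I\cdot\omega_X\subseteq\pi_*\omega_{\hX}(E)$. Taking products, we get $\lambda_m\le\ell(\scrO_X/I^m\scrO_X)$, and hence $\Vol(X)\le e(I\scrO_X)$. This finishes the proof if $I=R$.

Otherwise $a_i\ge1$ for all $i$. Also $k_i\ge n$, since $G_i$ lies over a closed point of a smooth variety of dimension $n+1$. So (\ref{eqcoef}) gives $m_i\le\frac{n+2}{n+1}(a_i+k_i)$. Using $\hX\sim-\sum_im_iG_i$ and then (\ref{eqLech}), we obtain
\begin{align*}
e(I\scrO_X)=F\cdot(-F)^{n-1}\cdot\hX&=\sum_im_i\,G_i\cdot(-F)^n\\
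&\le\frac{n+2}{n+1}\,(F+K_{Z/\Cee^N})\cdot(-F)^n\le(n+2)\,n!\,s_0.\qedhere
\end{align*}
\end{proof}

\section{Optimality of the constants}\label{section5}

We conclude with two families of examples, which complete the proofs of Theorems~\ref{main} and \ref{mainLech}.

\begin{example}
Let $X\subseteq\Cee^{n+1}$ be the cone over a smooth projective hyp
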